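\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\renewcommand{\setminus}{{\smallsetminus}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\e}{\epsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ii}{\mathrm{i}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\begin{document}

\title[The coarse volume conjecture]{Reciprocity, angle structures, and \\ the coarse volume conjecture}
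\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the colored Jones polynomials of any hyperbolic link $L$ determine its volume up to a universal factor. This proves the coarse volume conjecture of Futer, Kalfagianni, and Purcell. Our invariant $B(L)$ is a growth rate of values of the polynomials at roots of unity, and it satisfies $\vol(S^3\setminus L)\le B(L)\le C\vol(S^3\setminus L)$. The lower bound has the constant predicted by the volume conjecture. It comes from a reciprocity law for Turaev--Viro invariants.
\end{abstract}

\maketitle

\section{Introduction}

According to the volume conjecture \cite{kashaev, mm}, the colored Jones polynomials of a hyperbolic knot determine the volume of its complement. This has been verified for individual knots and for special families.

A second line of work looks for inequalities. Dasbach and Lin \cite{dl} bounded the volume of an alternating link, above and below, by linear functions of two coefficients of the Jones polynomial. Futer, Kalfagianni, and Purcell \cite{fkp} did the same for adequate links with highly twisted diagrams. They later found that these two coefficients do not control volume in general \cite{farey}. They then asked whether \emph{some} function of the colored Jones polynomials agrees with the volume of every hyperbolic knot, up to universal multiplicative and additive constants. This question is the \emph{coarse volume conjecture} \cite[Chapter 10]{guts}.

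In this paper, we answer it affirmatively for all hyperbolic knots and links. No hypothesis on diagrams is needed.

\subsection{Colored Jones polynomials and volume}

Let $L\subset S^3$ be a link. Let $J_{L,\mathbf n}$ be its colored Jones polynomial, where $\mathbf n$ lists the dimensions of the representations on the components. We use the normalization in which the unknot has the quantum integer $[n]$ as its value. All fractions below are in lowest terms, with positive denominator. Set
$$W_L(a/r)\;=\;\sum_{\mathbf n}\big|J_{L,\mathbf n}(e^{2\pi \ii a/r})\big|^2,$$
where every entry of $\mathbf n$ runs from $1$ to $r-1$.

\begin{define}
Let $\xi=p/s$ be rational and let $D$ be a positive integer. The fractions $a/r$ with $|as-pr|=D$ converge to $\xi$ as $r\to\infty$. Along these fractions, define
$$B_{\xi,D}(L)=\limsup_{r\to\infty}\,\frac{\pi Ds}{r}\,\log W_L(a/r),
\qquad\text{and set}\qquad B(L)=\sup_{\xi,D}\,B_{\xi,D}(L).$$
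\end{define}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that every hyperbolic link $L\subset S^3$ satisfies
$$\vol(S^3\setminus L)\;\le\;B(L)\;\le\;C\,\vol(S^3\setminus L).$$
\end{theorem}

In particular, two hyperbolic links with the same colored Jones polynomials have volumes within a factor of $C$.

The normalization of $B_{\xi,D}$ is modeled on Zagier's modularity conjecture \cite{zagier}. The number $B_{0,2}(L)$ is the growth rate that Chen and Yang \cite{cy} conjecture to equal the volume. Detcherry and Kalfagianni \cite{dk} proved that $B_{0,2}(L)\le C\vol(S^3\setminus L)$, and our upper bound adapts their argument. The new content of Theorem \ref{thm:main} is the lower bound.

\subsection{Growth of Turaev--Viro invariants}

Up to a simple factor, $W_L(x)$ is a Turaev--Viro invariant $\TV_L(x)$ of the link complement; see Section \ref{sec:statesum}. The lower bound follows from an inequality between these invariants at different roots of unity.

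\begin{theorem}\label{thm:growth}
Let $L$ be a hyperbolic link of volume $V$. There is an integer $d$ with the following property. Let $h$ be a sufficiently large even integer, and let $\gamma(x)=1/(h-x)$. Then there are constants $C',x_0>0$ such that
$$\sum_{l=1}^{d}\TV_L(\gamma^l x)\;\ge\;x^{C'}\,e^{V/(\pi x)}\;\TV_L(1/x)$$
for all $x=a/r\in(0,x_0)$ with $a,r$ odd and $a\ge3$. Consequently, $B_{\xi,3}(L)\ge V$ for at least one of the numbers $\xi=\gamma(0),\dots,\gamma^d(0)$.
\end{theorem}

The published lower bounds of this kind concern particular families. For example, the Chen--Yang conjecture holds for the figure--8 knot and the Borromean rings \cite{dky}, for fundamental shadow links \cite{bdky}, and for certain Dehn fillings of these \cite{mwyy, shen}. Those proofs find the asymptotics of an explicit sum, and must show that its leading terms do not cancel.

Our argument never evaluates such a sum. Instead, we form an integral whose integrand satisfies the same difference equations as the Turaev--Viro summand. The dihedral angles of an ideal triangulation bound this integral \emph{above} by roughly $e^{-V/(\pi x)}$. A residue calculation writes $\TV_L(1/x)$ as a sum of products of such integrals with auxiliary sums at $x$, so the auxiliary sums must be large. Finally, iterating $\gamma$ lets us trade the auxiliary sums for the values $\TV_L(\gamma^lx)$.

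Several of these ideas have precedents. Garoufalidis and Zagier \cite{gz} conjectured that quantum invariants and their ``descendants'' satisfy matrix functional equations with analytic coefficients. Garoufalidis and Kashaev \cite{gk} factored one--dimensional state integrals at rational parameters. Modularity has been proved in examples by Bettin and Drappeau \cite{bd} and by Wheeler \cite{wheeler}. The use of angle structures to choose contours is due to Andersen and Kashaev \cite{ak}. Our integrals are variants of those of Liu, Ming, Sun, Wu, and Yang \cite{lmswy}, whose work relates their decay to volume.

\subsection{Twist number}

Combining Theorem \ref{thm:main} with the volume estimate of \cite[Theorem 1.2]{fkp} gives a relation between twist number and colored Jones polynomials that does not require adequacy. Let $v_3$ be the volume of a regular ideal tetrahedron.

\begin{corollary}
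Suppose $L$ has a prime, twist--reduced diagram with $\mathrm{tw}\ge2$ twist regions, each of at least $7$ crossings. Then
$$0.70735\,(\mathrm{tw}-1)\;<\;B(L)\;<\;10\,C\,v_3\,(\mathrm{tw}-1).$$
\end{corollary}

\subsection{Organization of the paper}

Section \ref{sec:bounds} deduces Theorems \ref{thm:main} and \ref{thm:growth} from a functional equation, Theorem \ref{thm:fe}. The remaining sections prove that equation. Section \ref{sec:sums} introduces the auxiliary sums, Section \ref{sec:recip} proves the reciprocity law, and Section \ref{sec:angles} estimates the integrals. An appendix collects facts about the double sine function.

\section{Volume bounds}\label{sec:bounds}

Throughout, $\Lambda(\theta)=-\int_0^\theta\log|2\sin u|\,du$ is the Lobachevsky function. It satisfies $|\Lambda|\le v_3/2$.

\subsection{The state sum}\label{sec:statesum}

Consider an ideal triangulation of $S^3\setminus L$ with $t$ tetrahedra, and hence $2t$ faces and $t$ edges. Assign an integer $k_e$ to each edge and an integer $z=z_\Delta$ to each tetrahedron. For a face $f$, let $T_f$ be half the sum of the labels on its three edges. We call the assignment a \emph{state} if every $T_f$ is an integer.

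In a given tetrahedron, write $T_1,\dots,T_4$ for the numbers attached to the faces. Write $Q_1,Q_2,Q_3$ for the half--sums of the four labels left after omitting a pair of opposite edges. Incidences are always counted with multiplicity. For an edge $e$ of the tetrahedron,
\begin{equation}\label{eq:edge}
k_e=(Q_j-z)+(Q_{j'}-z)+(z-T_i)+(z-T_{i'}),
\end{equation}
where $Q_j,Q_{j'}$ involve $e$ and $T_i,T_{i'}$ do not.

Let $x=a/r$, with $a$ odd and $r\ge3$. Put $\{u\}=2\sin\pi ux$ and $\{u\}!=\{1\}\cdots\{u\}$. A state is \emph{admissible} if $\max T_i\le z\le\min(Q_1,Q_2,Q_3,r-2)$ in every tetrahedron. The Turaev--Viro invariant at $q=e^{\pi\ii x}$ is the following sum over admissible states:
\begin{multline}\label{eq:tv}
\TV_L(x)=\sum\ \prod_e(-1)^{k_e}\{k_e+1\}\ \prod_f\frac{(-1)^{T_f}\prod_{e\subset f}\{T_f-k_e\}!}{\{T_f+1\}!}\\
\times\prod_\Delta\frac{(-1)^z\{z+1\}!}{\prod_i\{z-T_i\}!\,\prod_j\{Q_j-z\}!}\,.
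\end{multline}
This is the usual formula \cite{cy,dky} with the $6j$--symbols written out; the powers of $\{1\}$ cancel. One may also use a triangulation with $v$ finite vertices, at the cost of a factor $(\{1\}/2r)^v$. Note that $\TV_L(-x)=\TV_L(x)=\TV_L(x+2)$.

Detcherry, Kalfagianni, and Yang \cite[Theorem 1.1(1)]{dky} proved that
\begin{equation}\label{eq:dky}
\TV_L(x)=\frac{2\sin^2\pi x}{r}\;W_L(x).
\end{equation}
A component of color $1$ can be erased without changing $J_{L,\mathbf n}$. Thus $W_L\ge1$, and $W_L\le W_{L'}$ whenever $L$ is a sublink of $L'$.

\subsection{The lower bound}

Let $\Q$ be the set of fractions with odd numerator and odd denominator. It is preserved by $x\mapsto x+2$ and by $x\mapsto-1/x$. We say that a function is meromorphic \emph{near} an interval if it is meromorphic on a complex neighborhood of the interval.

\begin{theorem}\label{thm:fe}
Let $L$ be a hyperbolic link of volume $V$. There exist $\tau_0\in(0,1)$, a row vector $g$ of $d$ functions meromorphic near $(0,\tau_0]$, and vectors $K(x)\in\CC^d$, defined for all $x\in\Q$ of large denominator, with the following properties.
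\begin{itemize}
\item[(a)] $K(x+2)=K(x)$, and the first coordinate of $K(x)$ is $\TV_L(x)$.
\item[(b)] $\TV_L(1/\tau)=g(\tau)K(\tau)$ for all but finitely many $\tau\in\Q\cap(0,\tau_0]$ with numerator at least $3$. For some $C'$, we have $|g(\tau)|\le\tau^{-C'}e^{-V/(\pi\tau)}$ as $\tau\to0$.
\item[(c)] For each even $h\ge1+1/\tau_0$, there is a $d\times d$ matrix $Z$, meromorphic near $I_h=[\frac1{h+1},\frac1{h-1}]$ and with first row $g$, such that
$$K(-1/\tau)=Z(\tau)K(\tau)$$
for all but finitely many $\tau\in\Q\cap I_h$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $I=[-1,1]$, so that $\gamma(I)=I_h\subset I$. Let $\mathbb F$ be the field of functions meromorphic near $I$. Composition with $\gamma$ embeds $\mathbb F$ in itself, and therefore preserves the ranks of matrices. In this proof, identities involving $K$ hold at all but finitely many points of $\Q\cap I$.

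By (a) and (c), $K(x)=Z(\gamma x)K(\gamma x)$. We first pass to a subspace on which this relation can be inverted. The column spaces of the products $Z(\gamma x)\cdots Z(\gamma^lx)$ form a decreasing sequence of subspaces of $\mathbb F^d$. Let $N$ be a matrix whose columns are a basis of the subspace where this sequence stabilizes. Then
\begin{equation}\label{eq:stable}
Z(\gamma x)N(\gamma x)=N(x)Z'(x)
\end{equation}
for an invertible matrix $Z'$ over $\mathbb F$. Iterating the relation for $K$ shows that $K(x)=N(x)K'(x)$ for a unique vector $K'(x)$. By (\ref{eq:stable}), $K'(x)=Z'(x)K'(\gamma x)$.

For a row vector $w$ over $\mathbb F$, define $\Phi w=(w\circ\gamma)\,Z'^{-1}$. Let $v$ be the first row of $N$. Then
$$(\Phi^lv)(x)\,K'(x)=\TV_L(\gamma^lx)\qquad(l\ge0).$$
Let $\mathcal S$ be the $\mathbb F$--span of all the $\Phi^lv$; it is spanned by those with $0\le l<d$. The map $\Phi$ sends $\mathcal S$ into itself and preserves linear independence. Hence $\Phi(\mathcal S)$ spans $\mathcal S$. In particular, we may choose a basis $w_1,\dots,w_s$ of $\mathcal S$ from among $\Phi v,\dots,\Phi^dv$, and $v$ lies in the span of the $\Phi w_i$.

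The first row of (\ref{eq:stable}) says that $(gN)\circ\gamma=vZ'$. This vector therefore lies in the span of the $w_i\circ\gamma$. It follows that all $(s+1)$--minors of the matrix with rows $gN,w_1,\dots,w_s$ vanish on $I_h$. By analytic continuation, they vanish on all of $(0,\tau_0]$.

Cramer's rule now gives $gN=\sum c_iw_i$, where each $c_i$ is an $\mathbb F$--linear combination of the entries of $g$. An element of $\mathbb F$ has at worst a pole at $0$. Thus, after enlarging $C'$, we have $|c_i(x)|\le x^{-C'}e^{-V/(\pi x)}$ for small $x>0$. By (b),
$$\TV_L(1/x)=\sum_i c_i(x)\,w_i(x)K'(x)\le x^{-C'}e^{-V/(\pi x)}\sum_{l=1}^d\TV_L(\gamma^lx),$$
which is the desired inequality.

Now take $x=3/r$, with $r$ prime to $6$. By (\ref{eq:dky}), $\TV_L(r/3)\ge1/2$ and $W_L\ge\TV_L$. So for some $l\in\{1,\dots,d\}$ and infinitely many $r$,
$$\log W_L(\gamma^l(3/r))\ge \frac{rV}{3\pi}-O(\log r).$$
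Write $\xi=\gamma^l(0)=p/s$ and $\gamma^l(3/r)=a'/r'$. Because $\gamma\in \mathrm{PSL}_2(\ZZ)$, we have $|a's-pr'|=3$ and $r'=sr+O(1)$. Hence $B_{\xi,3}(L)\ge V$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
If $S^3\setminus L$ has a triangulation with $t$ tetrahedra, with ideal and possibly finite vertices, then $B(L)\le8v_3t$.
\end{prop}

\begin{proof}
Fix $\xi=p/s$ and $D$, and write $x=a/r=\xi+\theta$, where $|\theta|=D/(rs)$. Let $0\le u<r$, and split the sum $\log|\{u\}!|=\sum_{i=1}^u\log|\{i\}|$ according to the residue $j$ of $i$ modulo $s$. Each part samples the function $\log|2\sin\pi(jp/s+y)|$ at spacing $s|\theta|$, for $y$ between $0$ and $u\theta$. This function has boundedly many intervals of monotonicity, its singularities are logarithmic, and every sampled value is at least $\log(4/r)$. So each part differs from the corresponding integral by $O(\log r)$. Since $\prod_j|2\sin\pi(j/s+y)|=|2\sin\pi sy|$, we get
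$$\log|\{u\}!|=\frac1{s\theta}\int_0^{u\theta}\log|2\sin\pi sy|\,dy+O(\log r)=-\frac{\Lambda(\pi su\theta)}{\pi s^2\theta}+O(\log r).$$

The sum (\ref{eq:tv}) has polynomially many terms, each with $16t$ factorials. As $\pi s^2|\theta|=\pi Ds/r$, equation (\ref{eq:dky}) gives $B_{\xi,D}(L)\le16t\cdot v_3/2$. If $a$ is even, we apply (\ref{eq:dky}) at $x+1$, which changes neither $W_L$ nor $|\{u\}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is contained in Theorem \ref{thm:growth}. By a theorem of J{\o}rgensen and Thurston (see \cite{kr}), $L$ is a sublink of a link $L'$ whose exterior can be triangulated with at most $C_0\vol(S^3\setminus L)$ tetrahedra, where $C_0$ is universal. Coning the boundary tori to ideal vertices multiplies this number by at most $5$. Thus $B(L)\le B(L')\le40v_3C_0\vol(S^3\setminus L)$.
\end{proof}

\subsection{How sharp is Theorem \ref{thm:main}?}

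The conjectures of \cite{cy, zagier} suggest that $B(L)$ equals the volume, so the lower bound should be optimal. We do not prove this equality, nor the conjectures of Kashaev and of Chen--Yang themselves. The constant $C$ is far from $1$. Also, Theorem \ref{thm:growth} gives volume growth at rational numbers $\xi$ arbitrarily close to $0$, but does not show that one may take $\xi=0$.

\section{Turaev--Viro invariants and cyclic sums}\label{sec:sums}

In this section, we place the state sum in a family of sums whose summands are periodic. We then show that finitely many of them control the rest.

\subsection{Linear forms}

Fix an ideal triangulation with $t$ tetrahedra. The states form a lattice $\Gamma$ of rank $n=2t$. We list $m=16t$ linear forms $\ell_j$ on $\Gamma$, each with an integer $c^0_j$. There is a block of eight forms for each tetrahedron, and a block of four for each face:
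$$\begin{array}{c|ccc|cc}
\ell_j& z& z-Q_1,\,z-Q_2,\,z-Q_3& T_1-z,\dots,T_4-z& T_f-k_e\ \ (e\subset f)&-T_f\\ \hline
c^0_j&2&0&0&1&-1
\end{array}$$
The forms in each block sum to zero. A real vector lies in $\Gamma$ exactly when all the $\ell_j$ are integral on it, so these forms generate the dual lattice $\Gamma^*$. Put $\langle k,k'\rangle=\sum_j\ell_j(k)\ell_j(k')$.

\begin{lemma}\label{lemma:even}
The integer $\langle k,k'\rangle$ is even for all $k,k'\in\Gamma$. Hence there are signs $\eta_j$ such that $\prod_j\eta_j^{\ell_j(k)}=(-1)^{\langle k,k\rangle/2}$ for all $k\in\Gamma$.
\end{lemma}

\begin{proof}
The odd labels of a state form a mod $2$ cycle on the dual spine. The mod $2$ second homology of a link exterior is generated by its boundary tori. So $\Gamma$ is generated by three kinds of vectors: the unit vector in a coordinate $z_\Delta$; twice the unit vector of an edge; and, for each cusp, the vector that counts the ends of each edge at that cusp.

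The first kind pairs with $k$ to give $8z-2\sum T_i$, which is even. On states with all $z=0$, expanding the definition gives
$$\langle k,k'\rangle=\frac12\sum_\Delta\Big(3\sum_{e\subset\Delta}k_ek'_e+\sum_{e\subset\Delta}k_e\sum_{e\subset\Delta}k'_e\Big).$$
Let $k'$ be twice the unit vector of $e$. Modulo $2$, this expression is the sum of the labels opposite $e$ in the tetrahedra around $e$. Those edges bound the disk of faces joining them to one end of $e$. Every face has even label sum, so the total is even.

Two distinct cusp vectors pair to a multiple of $6$, because two distinct corners of a tetrahedron contribute $(3+9)/2$. Finally, $\langle k,k\rangle\equiv\sum\ell_j(k)=0\pmod 2$ for every $k$. This proves evenness. It follows that $\langle k,k\rangle/2$ is additive modulo $2$, so it agrees modulo $2$ with a sum of some of the $\ell_j$.
\end{proof}

\subsection{Cyclic sums}

Let $\e=(\e',\e'')$ be a pair of small nonzero complex numbers. Put $\e_j=\eta_j\e'$ if $\ell_j$ belongs to a tetrahedron, and $\e_j=\eta_j\e''$ if it belongs to a face. Let $\lambda(k)=\sum_ek_e$, and define
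$$\D=\Big\{(b,c)\in\Gamma^*\times\ZZ^m\ :\ b+\sum c_j\ell_j\equiv\lambda\pmod{2\Gamma^*}\Big\}.$$
This is a coset of the lattice $\D_0$ defined in the same way with $0$ in place of $\lambda$. For $u\in\ZZ$, define $(y|u)_x$ by $(y|0)_x=1$ and $(y|u+1)_x=2\sin\pi(y+ux)\cdot(y|u)_x$. For $\delta=(b,c)\in\D$ and $k\in\Gamma$, set
$$f_x(\delta;k)=(-1)^{\lambda(k)}\,e^{\pi\ii xb(k)}\,\prod_j\big(\e_j\,\big|\,\ell_j(k)+c_j\big)_x.$$

Suppose $x=a/r\in\Q$. The number $\sum_{i<r}\lfloor ai/r\rfloor=(a-1)(r-1)/2$ is even, so $\prod_{i=0}^{r-1}2\sin\pi(y+ix)=2\sin\pi ry$. Therefore
$$(y|u+rv)_x=(-1)^{uv+v(v-1)/2}\,(2\sin\pi ry)^v\,(y|u)_x\qquad(v\in\ZZ).$$
When $k$ is replaced by $k+rk'$, the powers of $2\sin\pi r\e'$ and $2\sin\pi r\e''$ cancel within each block. The signs cancel by Lemma \ref{lemma:even} and the definition of $\D$. Thus $f_x(\delta;k)$ is $r\Gamma$--periodic, and we may define the \emph{cyclic sum}
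$$G_x(\delta;\e)=\sum_{k\in\Gamma/r\Gamma}f_x(\delta;k).$$
It is unchanged under $x\mapsto x+2$.

\begin{lemma}\label{lemma:basic}
Let $x=a/r\in\Q$ and $\delta=(b,c)\in\D$.
\begin{itemize}
\item[(a)] There is an integer $n_0$, depending only on the triangulation, such that $\widehat G_x(\delta;\e):=(\e'\e'')^{n_0}G_x(\delta;\e)$ is holomorphic at $\e=0$ whenever $r\ge\max|c_j|$.
\item[(b)] Let $\delta^\vee=(-b,(1-c_j)_j)\in\D$. Then
$$\sum_{k\in\Gamma/r\Gamma}f_x(\delta;k)^{-1}=G_{-x}(\delta^\vee;\e)\,\prod_j(2\sin\pi\e_j)^{-1}.$$
\end{itemize}
\end{lemma}

\begin{proof}
The function $(y|u)_x$ has order $\lceil u/r\rceil$ at $y=0$. Choosing representatives $k$ of size $O(r)$ proves (a). For (b), use the identity $(y|u)_x\,(y|1-u)_{-x}=2\sin\pi y$, and replace $k$ by $-k$.
\end{proof}

For a choice $\sigma$ of a sign $\sigma_e$ on each edge, let $\mu^\sigma=\sum\sigma_ek_e$ and $\delta^\sigma=(\mu^\sigma,c^0)$. The table above shows that $\delta^\sigma\in\D$.

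\begin{prop}\label{prop:coeff}
Let $x\in\Q$ have denominator $r\ge3$. Up to a nonzero constant independent of $x$, the invariant $\TV_L(x)$ is the coefficient of $(\e')^t(\e'')^{6t}$ in
$$\sum_\sigma\Big(\prod_e\sigma_e\,e^{\pi\ii x\sigma_e}\Big)\,G_x(\delta^\sigma;\e).$$
\end{prop}

\begin{proof}
Fix a state $k$ and a tetrahedron. Its eight integers $u_j=\ell_j(k)+c^0_j$ sum to $2$. So its block vanishes to order $\sum\lceil u_j/r\rceil\ge1$ in $\e'$. Equality holds exactly when the least nonnegative residues of the $-u_j$ modulo $r$ sum to $r-2$. For an admissible state, these residues are $r-2-z$, $Q_j-z$, and $z-T_i$, and equality holds.

Conversely, suppose equality holds in every tetrahedron. In each one, we can solve uniquely for six labels and a number $z$ that make $r-2-z$, $Q_j-z$, and $z-T_i$ equal to the eight residues. By (\ref{eq:edge}), the new labels lie in $[0,r-2]$ and are congruent to the old ones modulo $r$. So they agree from one tetrahedron to the next, and define an admissible state. As $r$ is odd, this state lies in $k+r\Gamma$. It is the only admissible state in that class.

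Thus only the admissible states contribute to the coefficient of $(\e')^t$. For $0\le u<r$, as $y\to0$,
$$(y|u+1)_x\sim2\pi y\,\{u\}!\qquad\text{and}\qquad(y|-u)_x\to(-1)^u/\{u\}!.$$
These limits give the face and tetrahedron factors of (\ref{eq:tv}), including the signs $(-1)^{T_f}$ and $(-1)^z$, multiplied by $\pm(2\pi\e')^t(2\pi\e'')^{6t}$. The sum over $\sigma$ and the sign $(-1)^{\lambda(k)}$ give the edge factors, multiplied by $\ii^t$.
\end{proof}

\subsection{Finiteness}\label{sec:finite}

Choose a basis $\be_1,\dots,\be_n$ of $\Gamma$, with coordinates $k_1,\dots,k_n$. Put $q=e^{\pi\ii x}$ and $Y_i=q^{2k_i}$. If $\alpha\in\D_0$, the parity condition ensures that
\begin{equation}\label{eq:ratio}
f_x(\delta+\alpha;k)=R_\alpha(Y)\,f_x(\delta;k)
\end{equation}
for a rational function $R_\alpha$. Its coefficients depend on $q$ and on the numbers $e^{\pi\ii\e_j}q^{c_j}$. If the $\ZZ^m$--part of $\alpha$ is nonnegative, $R_\alpha$ is a Laurent polynomial of degree $O(|\alpha|)$. Moreover,
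\begin{equation}\label{eq:shift}
\begin{split}
Y^\beta f_x(\delta;k)&=f_x(\delta+(2\beta,0);k),\\
f_x(\delta;k+\be_i)&=\pm\, q^{b(\be_i)}f_x(\delta+(0,\ell(\be_i));k),
\end{split}
\end{equation}
where $\ell=(\ell_1,\dots,\ell_m)$. The next statement is a form of the finiteness theorem for holonomic $q$--difference systems \cite{sabbah}. We include a short proof.

\begin{prop}\label{prop:finite}
There are $\delta_1,\dots,\delta_{d_0}\in\D$ with the following property. For every $\delta\in\D$ and every $n_1$, there are polynomials $P_i(q,\e)\in\CC(q)[\e',\e'']$ such that
$$\widehat G_x(\delta;\e)=\sum_iP_i(e^{\pi\ii x},\e)\,\widehat G_x(\delta_i;\e)+O(|\e|^{n_1})$$
for each $x\in\Q$ of sufficiently large denominator.
\end{prop}

\begin{proof}
Treat $q$, $e^{\pi\ii\e'}$, $e^{\pi\ii\e''}$, and the $Y_i$ as indeterminates. Let $\mathcal O=\CC(q)[e^{\pm\pi\ii\e'},e^{\pm\pi\ii\e''}]$, and let $\mm\subset\mathcal O$ be the ideal of $\e=0$. By (\ref{eq:ratio}), we may view all the $f(\delta)$ as rational multiples of one of them. Let $\M$ be their span over $\mathcal O$. By (\ref{eq:shift}), $\M$ is preserved by the $Y_i^{\pm1}$ and by the shifts $E_i\colon k\mapsto k+\be_i$. These satisfy $E_iY_i=q^2Y_iE_i$.

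We claim that $\M/(\mm\M+\sum(E_i-1)\M)$ has finite dimension over $\CC(q)$. Suppose $f(\delta_1),\dots,f(\delta_s)$ are independent in this quotient, and choose dual functionals $\phi_1,\dots,\phi_s$ on it. For any polynomial $P$ and any $f\in\M$, shift invariance gives
$$\phi_i(Y^\beta P(E)f)=P(q^{-2\beta})\,\phi_i(Y^\beta f).$$
Take $P(E)=\prod_{i=1}^n\prod_{0<|v|\le u}(E_i-q^{2v})$, and consider the $s(u+1)^n$ elements $Y^\beta P(E)f(\delta_j)$ with $\beta\in\{0,\dots,u\}^n$. For $\beta'$ in the same range, the functional $\phi_i\circ Y^{-\beta'}$ is nonzero on such an element exactly when $(i,\beta')=(j,\beta)$. So these elements are independent in $\M/\mm\M$.

On the other hand, (\ref{eq:ratio}) and (\ref{eq:shift}) express all of them as multiples of a single $f(\delta)$ by Laurent polynomials in $Y$ of degree $O(u)$. For large $u$, the implied constant depends only on the triangulation. Hence $s(u+1)^n=O(u^n)$, which bounds $s$ and proves the claim.

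Let $f(\delta_1),\dots,f(\delta_{d_0})$ span the quotient. By iteration,
$$\M=\sum_i\mathcal Of(\delta_i)+\sum_i(E_i-1)\M+\mm^{n_1}\M.$$
Write $f(\delta)$ in this form. The resulting identity involves finitely many elements of $\D$ and of $\CC(q)$, so it may be specialized at any $x\in\Q$ of large denominator. Now sum over $\Gamma/r\Gamma$ and multiply by $(\e'\e'')^{n_0}$. The middle terms vanish by periodicity, and the last term is $O(|\e|^{n_1})$ by Lemma \ref{lemma:basic}(a).
\end{proof}

\section{A reciprocity law}\label{sec:recip}

We now relate the cyclic sums at $1/\tau$ to those at $-\tau$, for $\tau>0$. Let $S(y)$ be the double sine function with periods $\tau$ and $1$; see the appendix. It satisfies
\begin{equation}\label{eq:S}
S(y+\tau)=2\sin(\pi y)\,S(y),\qquad S(y+1)=2\sin(\pi y/\tau)\,S(y).
\end{equation}
For a parameter $p=(b,c)\in(\Gamma^*\otimes\CC)\times\CC^m$ and a point $w\in\Gamma\otimes\CC=\CC^n$, define
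$$F_p(w)=e^{\pi\ii b(w)/\tau}\,\prod_jS(\ell_j(w)+c_j).$$
The \emph{tube} about a point $w^0\in\RR^n$ is the set where $|\re w_i-w^0_i|\le2\tau$ for all $i$. We write $\mathcal I(p)=\int_{w^0+\ii\RR^n}F_p(w)\,dw$.

\begin{theorem}\label{thm:recip}
There are a finite set $\Xi\subset\D_0$ and Laurent polynomials $A_{\alpha,\alpha'}$, for $\alpha,\alpha'\in\Xi$, that depend only on the triangulation and have the following property. Let $\tau\in\Q$ be positive, let $\delta=(b,c)$ and $\tilde\delta$ lie in $\D$, and put
$$p=(0,(\e_j))+\tau\delta+\tilde\delta.$$
Suppose that each $F_{p+\tau\alpha}$, $\alpha\in\Xi$, is holomorphic and decays exponentially on the tube about $w^0$. Then
$$G_{1/\tau}(\tilde\delta;\e/\tau)=\prod_jS(\tau+\e_j)^{-1}\sum_{\alpha,\alpha'\in\Xi}\pm A_{\alpha,\alpha'}\;\mathcal I(p+\tau\alpha)\;G_{-\tau}\big((\delta+\alpha')^\vee;\e\big).$$
Here $A_{\alpha,\alpha'}$ is evaluated at $q=e^{\pi\ii\tau}$ and at the numbers $q^{b(\be_i)}$ and $e^{\pi\ii\e_j}q^{c_j}$. The signs do not depend on $\tau$ or $\e$.
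\end{theorem}

\begin{proof}
Write $\tau=a/r$. We study the function $\Psi(w,k)=F_p(w)/f_\tau(\delta;k)$, where $k\in\Gamma/r\Gamma$.

\smallskip
\emph{Step 1: Values at lattice points.} By (\ref{eq:S}), for integers $u$ and $v$,
$$S(y+\tau u+v)=(-1)^{uv}\,S(y)\,(y|u)_\tau\,(y/\tau|v)_{1/\tau}.$$
We apply this to each factor of $F_p(\tau k+l)$, where $k,l\in\Gamma$. By Lemma \ref{lemma:even} and the definition of $\D$, the signs that depend on $k$ and $l$ multiply to $(-1)^{\lambda(k)+\lambda(l)}$. Therefore
\begin{equation}\label{eq:lattice}
\Psi(\tau k+l,k)=\pm\, f_{1/\tau}(\tilde\delta;l)\,\prod_jS(\e_j),
\end{equation}
where $f_{1/\tau}$ is taken at $\e/\tau$ and the sign depends only on $\delta$ and $\tilde\delta$.

\smallskip
\emph{Step 2: A Koszul cycle.} Put $X_i=e^{2\pi\ii w_i}$, $Y_i=q^{2k_i}$, and $u_i=X_i/Y_i-1$. Let $t_i$ be the shift $(w,k)\mapsto(w+\tau\be_i,k+\be_i)$. It fixes every $u_j$. By (\ref{eq:S}), $F_{p+\tau\alpha}=\pm R_\alpha(X)F_p$, with $R_\alpha$ as in (\ref{eq:ratio}). In the same way, because $\tilde\delta\in\D$,
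$$t_i\Psi=\frac{\rho_i(X)}{\rho_i(Y)}\,\Psi,\qquad\text{where }\rho_i=R_{(0,\ell(\be_i))}.$$

For the rest of this step, treat $q$, $q^{b(\be_i)}$, and $e^{\pi\ii\e_j}q^{c_j}$ as indeterminates. Let $\mathcal K$ be the ring of Laurent polynomials in them. Let $\G$ be the $\mathcal K$--span of the elements $R_\alpha(X)R_{\alpha'}(Y)^{-1}\Psi$, for $\alpha,\alpha'\in\D_0$. It is preserved by the commuting operators $t_i$ and $u_j$. Taking the $\ZZ^m$--parts of $\alpha$ very negative and those of $\alpha'$ very positive, we see that $\G$ is an increasing union of free modules of rank one over $\mathcal K[X^{\pm1},Y^{\pm1}]$. The sequence $u_1,\dots,u_n$ is regular in this ring. So its Koszul complex on $\G$ is exact in positive degrees.

Next, split $(0,\ell(\be_i))=\alpha^++\alpha^-$ in $\D_0$, using the positive and negative parts of $\ell(\be_i)$. Then $\rho_i=P_+/P_-$, where $P_+=R_{\alpha^+}$ and $P_-=1/R_{\alpha^-}$ are Laurent polynomials. Thus
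$$(t_i-1)\Psi=\big(P_+(X)P_-(Y)-P_-(X)P_+(Y)\big)\,R_{\alpha^-}(X)\,R_{\alpha^+}(Y)^{-1}\,\Psi.$$
The first factor vanishes when $X=Y$, so $(t_i-1)\Psi\in\sum_ju_j\G$.

Form the Koszul complex $\G\otimes\bigwedge(\bt_1,\dots,\bt_n,\bu_1,\dots,\bu_n)$. Its differential is $\partial'+\partial''$, where $\partial'$ replaces $\bt_i$ by $t_i-1$ and $\partial''$ replaces $\bu_i$ by $u_i$. Start with $\Omega_0=\Psi\,\bt_1\cdots\bt_n$. By the last paragraph, $\partial'\Omega_0=-\partial''\Omega_1$ for some $\Omega_1$ of degree one in the $\bu_i$. Suppose $\partial'\Omega_{s-1}=-\partial''\Omega_s$. Then $\partial''\partial'\Omega_s=\partial'\partial'\Omega_{s-1}=0$, so exactness provides $\Omega_{s+1}$ with $\partial'\Omega_s=-\partial''\Omega_{s+1}$. The sum $\Omega=\Omega_0+\dots+\Omega_n$ is a cycle.

Let $\Psi_i$ be the coefficient of $\bu_1\cdots\bu_i\,\bt_{i+1}\cdots\bt_n$ in $\Omega$, so $\Psi_0=\Psi$. The coefficient of $\bu_1\cdots\bu_{i-1}\,\bt_{i+1}\cdots\bt_n$ in the boundary of $\Omega$ vanishes. This says that
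\begin{equation}\label{eq:koszul}
u_i\Psi_i+(t_i-1)\Psi_{i-1}=\sum_{j<i}(t_j-1)\Psi_{ij}+\sum_{j>i}u_j\Psi_{ij}
\end{equation}
for certain $\Psi_{ij}\in\G$. Let $\Xi$ contain all the $\alpha$ and $\alpha'$ needed to write the $\Psi_i$, the $\Psi_{ij}$, and the terms of (\ref{eq:koszul}). Let $A_{\alpha,\alpha'}\in\mathcal K$ be the coefficients of $\Psi_n$.

\smallskip
\emph{Step 3: Residues.} Give the indeterminates their numerical values. All the functions in (\ref{eq:koszul}) are now holomorphic and exponentially decaying on the tube. Move $w^0$ slightly so that no $rw^0_i$ is an integer. We define three operations on the pair of variables $(w_i,k_i)$, in which $k_i$ runs over $\ZZ/r$:
$$\mathsf a_i\phi=\sum_{k_i}\int_{w^0_i+\ii\RR}\phi\,dw_i,\qquad
\mathsf h_i\phi=\mathsf a_i(\phi/u_i),\qquad
\mathsf d_i\phi=\sum_{k_i}\ \sum_{\substack{w_i\in\tau k_i+\ZZ\\ w^0_i<w_i<w^0_i+\tau}}\phi.$$
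Operations with different indices commute. We have
$$\mathsf d_i(u_i\phi)=0,\quad\mathsf h_i(u_i\phi)=\mathsf a_i\phi,\quad\mathsf a_i((t_i-1)\phi)=0,\quad\mathsf h_i((t_i-1)\phi)=\mathsf d_i\phi.$$
The first two identities are immediate. The last two follow by moving the line of integration through a distance $\tau$, since $1/u_i$ has residue $1/(2\pi\ii)$ at each pole.

Applying $\mathsf a_1\cdots\mathsf a_{i-1}\,\mathsf h_i\,\mathsf d_{i+1}\cdots\mathsf d_n$ to (\ref{eq:koszul}) kills the right side, and leaves
$$\mathsf a_1\cdots\mathsf a_i\,\mathsf d_{i+1}\cdots\mathsf d_n\Psi_i=-\,\mathsf a_1\cdots\mathsf a_{i-1}\,\mathsf d_i\cdots\mathsf d_n\Psi_{i-1}.$$
Hence $\mathsf d_1\cdots\mathsf d_n\Psi=(-1)^n\,\mathsf a_1\cdots\mathsf a_n\Psi_n$.

The left side of this equation is a sum over the $a^n$ points of $\frac1r\Gamma$ in a cube of side $\tau$. Each has the form $\tau k+l$ for exactly one class $k$ modulo $r$, and $l$ then runs once through $\Gamma/a\Gamma$. By (\ref{eq:lattice}), this side is $\pm\, G_{1/\tau}(\tilde\delta;\e/\tau)\prod S(\e_j)$. The right side is
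$$\sum_{\alpha,\alpha'}\pm A_{\alpha,\alpha'}\;\mathcal I(p+\tau\alpha)\sum_{k}f_\tau(\delta+\alpha';k)^{-1}.$$
Lemma \ref{lemma:basic}(b) and equation (\ref{eq:S}) complete the proof.
\end{proof}

\section{Estimates from angle structures}\label{sec:angles}

From now on, $L$ is hyperbolic with volume $V$. Subdivide the Epstein--Penner decomposition of $S^3\setminus L$, inserting flat tetrahedra where necessary \cite{ep, pp}. The result is an ideal triangulation in which each tetrahedron has angles $\alpha_1,\alpha_2,\alpha_3\ge0$ on its three pairs of opposite edges. These angles sum to $\pi$ in each tetrahedron and to $2\pi$ around each edge.

A \emph{triangle} will mean a triple of nonnegative angles with sum $\pi$. Its \emph{volume} is the sum of the three values of $\Lambda$. A triangle with a zero angle is \emph{flat}, and has volume $0$. The triangles $(\alpha_1,\alpha_2,\alpha_3)$ of our triangulation have total volume $V$.

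\subsection{Eight triangles for each tetrahedron}

\begin{lemma}\label{lemma:triangles}
Fix a tetrahedron with angles $\alpha_e$, and any signs $\sigma_e$ on its six edges. One can assign a triangle $(\phi_j,\psi_j,\chi_j)$ to each of its eight forms $\ell_j$ so that the following hold.
\begin{itemize}
\item[(a)] For some $\chi$, we have $\chi_j=\chi$ on the forms $z$ and $z-Q_i$, and $\chi_j=\pi-\chi$ on the forms $T_i-z$.
\item[(b)] $\sum_j(\phi_j-\psi_j)\,\ell_j=\sum_e\sigma_e\alpha_ek_e$.
\item[(c)] The eight triangles have total volume twice that of the tetrahedron.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y_1,y_2,y_3$ be the labels around one face, and $y_1',y_2',y_3'$ the opposite labels. Put $y^\pm=y\pm y'\in\RR^3$ and $\zeta=z-\frac14\sum y_i^+$. The two groups of forms in (a) are
$$\zeta+\tfrac14\,\kappa\cdot y^+\qquad\text{and}\qquad-\zeta+\tfrac14\,\kappa\cdot y^-,$$
where $\kappa$ runs over the four vectors in $\{\pm1\}^3$ whose entries have product $1$.

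The right side of (b) is $A^+\cdot y^++A^-\cdot y^-$, where for each $i$ one of $A_i^+,A_i^-$ is $\pm\alpha_i$ and the other is $0$. So (b) holds if, for some $\theta$, we take
$$\phi_j-\psi_j=\theta+\kappa\cdot A^+\ \text{ on the first group},\qquad\phi_j-\psi_j=\theta+\kappa\cdot A^-\ \text{ on the second}.$$
The two groups play symmetric roles, so there are two cases.

\smallskip
\emph{Case 1: $A^+$ contains two angles, say $\alpha_1$ and $\alpha_2$, and $A^-$ contains $\alpha_3$.} Take $\theta=0$ and $\chi=\alpha_3$. The first group consists of two flat triangles and two copies of $(\alpha_1,\alpha_2,\alpha_3)$, up to order. The second group is flat.

\smallskip
\emph{Case 2: $A^+$ contains all three angles.} Exchanging every $\phi_j$ with $\psi_j$ negates (b). So we may assume that $\kappa\cdot A^+$ takes the values $\pi$ and $2\alpha_i-\pi$. Take $\theta=-\chi$. Then five of the triangles are flat, and the other three are $(\alpha_i-\chi,\,\pi-\alpha_i,\,\chi)$. If the tetrahedron is flat, let $\chi=0$.

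Otherwise, let $\chi$ be the Brocard angle of a Euclidean triangle $P_1P_2P_3$ with angles $\alpha_i$. Thus there is an interior point $O$ with $\angle OP_1P_2=\angle OP_2P_3=\angle OP_3P_1=\chi$. It cuts $P_1P_2P_3$ into exactly our three triangles. In the upper half--space, the ideal tetrahedra over them fill the convex hull of $O,P_1,P_2,P_3,\infty$. This hull is also the union of the tetrahedra $\infty P_1P_2P_3$ and $OP_1P_2P_3$. The dihedral angle of the latter along $P_1P_2$ is $(\pi-\alpha_2)-\alpha_3=\alpha_1$, and similarly along the other sides. So both tetrahedra have angles $\alpha_1,\alpha_2,\alpha_3$, which proves (c).
\end{proof}

\subsection{Decay of the integrals}

Fix signs $\sigma$ on the edges, and apply Lemma \ref{lemma:triangles} to every tetrahedron. Give each form that belongs to a face the triangle $(0,0,\pi)$. Let $w^\sigma\in\Gamma\otimes\RR$ be the point with $k_e=-1$ on every edge and $z=-2+\chi/2\pi$ in every tetrahedron. At this point $T_f=-3/2$ and $Q_i=-2$, so
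$$\beta_j:=\ell_j(w^\sigma)+c^0_j=\chi_j/2\pi\in[0,\tfrac12]\qquad\text{for every }j.$$

Let $H(\beta,v)=\int_\beta^{1/2}\log|2\sin\pi(u+\ii v)|\,du$. The angles around each edge sum to $2\pi$, so $\sum_j(\phi_j-\psi_j)\ell_j=2\pi\mu^\sigma$. The triangles have total volume $2V$. Hence Lemma \ref{lemma:H} of the appendix gives
\begin{equation}\label{eq:level}
\pi\mu^\sigma(v)+\sum_jH(\beta_j,\ell_j(v))\;\ge\;V/\pi\qquad\text{for all }v\in\RR^n.
\end{equation}

Below, parameters are measured in the supremum norm.

\begin{prop}\label{prop:decay}
For every $\sigma$ and every $R>0$, there are $\delta^*\in\D$ and $\tau_0,C'>0$ with the following property. Let $0<\tau\le\tau_0$ and $|p-\tau\delta^*-\delta^\sigma|\le R\tau$. Then $F_p$ is holomorphic on the tube about $w^\sigma$, and on this tube
$$|F_p(w)|\le\tau^{-C'}\exp\Big(-\frac V{\pi\tau}-|\im w|\Big).$$
Furthermore, $\mathcal I(p)$ extends holomorphically in $(\tau,p)$ near every such point.
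\end{prop}

\begin{proof}
Let $\delta^*=(\lambda,c^*)$, where $c^*_j=2M$ if $\beta_j=0$ and $c^*_j=-2M'$ if $\beta_j>0$. Here $M'\ge M\ge1$ are integers. Write $p=(b,c)$, $y_j=\ell_j(w)+c_j$, and $v=\im w$. Choose $M$, in terms of $R$ and the triangulation, so that $|\re y_j-\beta_j-\tau c_j^*|\le M\tau$ on the tube. For small $\tau$, every $\re y_j$ then lies in $[\tau,\frac12]$, so $F_p$ is holomorphic.

We have $\im y_j=\ell_j(v)+O(\tau)$, and $H$ is Lipschitz in its second variable. The integrand of $H(\beta,v)$ is always at most $\pi|v|+1$. It is at least $\pi|v|-O(1)$ when $u$ is bounded away from $0$. Lemma \ref{lemma:S} therefore gives
$$\log|S(y_j)|\le-\frac{H(\beta_j,\ell_j(v))}\tau+O\Big(\log\frac1\tau\Big)+
\begin{cases}(C_1+3\pi M)\,|\ell_j(v)|&\text{if }\beta_j=0,\\ (C_1-\pi M')\,|\ell_j(v)|&\text{if }\beta_j>0,\end{cases}$$
where $C_1$ is absolute. Also, $\log|e^{\pi\ii b(w)/\tau}|=-\pi\mu^\sigma(v)/\tau+O(1+|v|)$, with a constant independent of $M'$.

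The forms with $\beta_j>0$ include all those belonging to faces, and at least four from each tetrahedron. So they span $\Gamma^*\otimes\RR$. Taking $M'$ large and applying (\ref{eq:level}) gives the stated bound.

For complex $\tau$, we integrate over the points $w=w^\sigma+\ii\sqrt\tau\,v$ with $v\in\RR^n$. By (\ref{eq:asymp}), $\log|F_p(w)|$ is then within a locally uniform constant of a linear function of $v$ plus a combination of the $|\ell_j(v)|$. The coefficients are continuous in $(\tau,p)$. At the given real $\tau$, this homogeneous function is negative for all $v\ne0$, by the bound just proved. So it remains negative nearby, and the integral converges locally uniformly.
\end{proof}

\subsection{The functional equation}

\begin{proof}[Proof of Theorem \ref{thm:fe}]
Take $\delta_1,\dots,\delta_{d_0}$ from Proposition \ref{prop:finite}, and let $n_1=2n_0+7t+1$. The first coordinate of $K(x)$ is $\TV_L(x)$. The other coordinates are the Taylor coefficients of total degree less than $n_1$ of the functions $\widehat G_{-x}(\delta_i;\e)$. Part (a) is clear.

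Let $R=1+\max_{\alpha\in\Xi}|\alpha|+\max_{i,\sigma}|\delta_i-\delta^\sigma|$. For each $\sigma$, take $\delta^*$ from Proposition \ref{prop:decay}, with a common value of $\tau_0$. We restrict to $|\e|\le\tau/2$.

For (b), apply Theorem \ref{thm:recip} with $\tilde\delta=\delta^\sigma$ and $\delta=\delta^*$. Its hypothesis holds by Proposition \ref{prop:decay}. Multiply the resulting identity by $(\e'\e'')^{n_0}$, and use Proposition \ref{prop:finite} to rewrite the finitely many cyclic sums on the right in terms of the $\widehat G_{-\tau}(\delta_i;\e)$. This excludes only those $\tau$ of bounded denominator. Now compare coefficients of $(\e')^{n_0+t}(\e'')^{n_0+6t}$, and sum over $\sigma$ as in Proposition \ref{prop:coeff}.

We obtain $\TV_L(1/\tau)=g(\tau)K(\tau)$. Each entry of $g$ is a finite sum of products of a power of $\tau$, a power of $e^{\pi\ii/\tau}$, a rational function of $e^{\pi\ii\tau}$, and a Taylor coefficient in $\e$ of
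$$\mathcal I(p+\tau\alpha)\,\prod_jS(\tau+\e_j)^{-1}.$$
So $g$ is meromorphic near $(0,\tau_0]$. By Lemmas \ref{lemma:H} and \ref{lemma:S}, $\log|S(\tau+\e_j)|=O(\log\frac1\tau)$. Proposition \ref{prop:decay} and Cauchy's estimates on $|\e|\le\tau/2$ now give the bound on $g$.

For (c), fix one $\sigma$. Apply Theorem \ref{thm:recip} with
$$\tilde\delta=\delta_i\qquad\text{and}\qquad\delta=\delta^*+h(\delta^\sigma-\delta_i).$$
The parameter is then
$$p=(0,(\e_j))+\tau\delta^*+\delta^\sigma+(1-h\tau)(\delta_i-\delta^\sigma).$$
For $\tau\in I_h$ we have $|1-h\tau|\le\tau$, so Proposition \ref{prop:decay} again applies to every $p+\tau\alpha$. Rewrite the right side as before, and compare all coefficients of degree less than $n_1$. This expresses each remaining coordinate of $K(-1/\tau)$ as a combination of the coordinates of $K(\tau)$, with coefficients meromorphic near $I_h$. Together with $g$, these rows form the matrix $Z$.
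\end{proof}

\appendix
\section{The double sine function}

We use the following standard facts; see \cite{kls, ruijsenaars}, noting that some authors write $1/S$ for our $S$. For $\tau>0$ and $0<\re y<1+\tau$,
\begin{equation}\label{eq:integral}
\log S(y)=\int_0^\infty\Big(\frac{\sinh((1+\tau-2y)u)}{2\sinh(\tau u)\sinh u}-\frac{1+\tau-2y}{2\tau u}\Big)\frac{du}u.
\end{equation}
This function extends meromorphically in $y$ and satisfies (\ref{eq:S}). It also extends to $\tau\in\CC\setminus(-\infty,0]$. Put $\zeta=y/\sqrt\tau$ and $\omega=(1+\tau)/\sqrt\tau$. Then $S$ is jointly holomorphic and nonzero where $0<\re\zeta<\re\omega$, and there
\begin{equation}\label{eq:asymp}
\log|S(y)|=\pi\,|\im\zeta|\,\re(\zeta-\omega/2)+O(1),
\end{equation}
locally uniformly in $\tau$ and $\re\zeta$.

Recall that $H(\beta,v)=\int_\beta^{1/2}\log|2\sin\pi(u+\ii v)|\,du$.

\begin{lemma}\label{lemma:H}
For $0\le\beta\le\frac12$, we have $H(\beta,0)=\Lambda(\pi\beta)/\pi$, and $H$ is $\frac\pi2$--Lipschitz in $v$. For every triangle $(\phi,\psi,2\pi\beta)$ and every $v\in\RR$,
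$$H(\beta,v)\ \ge\ \frac{\Lambda(\phi)+\Lambda(\psi)+\Lambda(2\pi\beta)}{2\pi}-\frac{(\phi-\psi)\,v}2.$$
\end{lemma}

\begin{proof}
The first formula is the definition of $\Lambda$. By continuity, we may assume that the triangle is not flat. The Cauchy--Riemann equations give
$$\partial_vH=\arg\sin\pi(\beta+\ii v)=\arctan(\cot\pi\beta\,\tanh\pi v).$$
So $H$ is convex and $\frac\pi2$--Lipschitz in $v$.

For each $v$, consider the triangle with third angle $2\pi\beta$ and $\sin\psi/\sin\phi=e^{2\pi v}$. By the law of tangents, $\partial_vH=(\psi-\phi)/2$. Along this family, the right side of the inequality has the same derivative, because its partial derivative in $\psi$ vanishes. The two sides agree at $v=0$, by the identity $\Lambda(2\theta)=2\Lambda(\theta)-2\Lambda(\frac\pi2-\theta)$. Thus, for any fixed triangle, the right side is a tangent line to the convex function $H(\beta,\cdot)$.
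\end{proof}

\begin{lemma}\label{lemma:S}
For $0<\tau\le\frac14$, $\ \frac\tau2\le\beta\le\frac12$, and $v\in\RR$,
$$\log|S(\beta+\ii v)|=-H(\beta,v)/\tau+O\big(|v|+\log(1/\tau)\big),$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
Choose an integer $s\ge0$ such that $\beta+s\tau=\frac{1+\tau}2+\theta$ with $|\theta|\le\frac\tau2$. By (\ref{eq:S}),
$$\log|S(\beta+\ii v)|=\log|S(\beta+s\tau+\ii v)|-\sum_{i=0}^{s-1}\log|2\sin\pi(\beta+i\tau+\ii v)|.$$
On $(0,\frac12]$, the function $u\mapsto\log|2\sin\pi(u+\ii v)|$ is increasing, with values between $\log4u$ and $\pi|v|+1$. So the sum equals $H(\beta,v)/\tau$, up to the stated error. By (\ref{eq:integral}), the remaining term is
$$\int_0^\infty\Big(\frac\theta{\tau u}-\frac{\sinh(2\theta u)\cos(2vu)}{2\sinh(\tau u)\sinh u}\Big)\frac{du}u.$$
Since $|2\theta|\le\tau$, the integrand is $O(u^{-2})$ for $u\ge1$, and $O\big(1+(1-\cos2vu)/u^2\big)$ for $u\le1$. Hence the integral is $O(1+|v|)$.
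\end{proof}

\end{document}
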